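\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tV}{\widetilde V}
\newcommand{\length}{\operatorname{length}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Sing}{\operatorname{Sing}}

\title{Irreducibility of Severi Varieties on Arbitrary Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Families of irreducible $\delta$-nodal curves in a sufficiently ample linear system $|L|$, on an arbitrary smooth complex projective surface, are considered. They are shown to be irreducible for $\delta\le 7L^2/40$. The nodes are shown to be in general position exactly when $3\delta\le\dim|L|$. Reducible families with $\delta=L^2/4$ are also constructed.
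\end{abstract}

\section{Introduction}

Given a line bundle $L$ on a smooth complex projective surface $X$, the irreducible curves in $|L|$ with $\delta$ nodes and no other singularities are parametrized by the \emph{Severi variety} $V_\delta(L)$. In the plane these varieties are irreducible, by a theorem of Harris \cite{Ha}. Moreover, with one exception, the nodes of a plane curve can be assigned at general points as soon as the obvious condition $3\delta\le\dim|L|$ holds, see \cite{AC} and \cite{Tr}. The problem of deciding when $V_\delta(L)$ is irreducible on other surfaces is among those listed by Chiantini and Ciliberto in \cite{CC1}, where reducible examples on general surfaces in $\PP^3$ are found.

Smoothness is well understood: the method of Chiantini and Sernesi \cite{CS} gives it for $\delta$ up to about $L^2/4$. Much less is known about irreducibility. On an arbitrary surface, a nonempty $V_\delta(L)$ is irreducible if $L$ is $(3\delta-1)$-very ample \cite{Km}, and Ballico \cite{Ba} showed that it is enough for $L$ to be $(2\delta-1)$-spanned. For $L=mA$ these criteria allow a number of nodes that is only linear in $m$, while $\dim|L|$ is quadratic. Keilen \cite{K1,K2} obtained quadratic bounds on surfaces with a controlled N\'eron--Severi group, namely certain surfaces of Picard number one, products of curves and ruled surfaces. On a $K3$ surface of Picard number one and large degree, for instance, his bound is about $6L^2/121$, see \cite{CD}. Finer results are available for primitive classes on $K3$ and abelian surfaces \cite{CD,BL,Za}.

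The main goal of this work is to prove irreducibility for a quadratic number of nodes, with a universal constant and with no assumption on the surface. We assume that $L$ is ample and that
\begin{equation}\label{P}
L\cdot\Gamma\ \ge\ 1000\,\max\{1,\,|K_X\cdot\Gamma|\}\qquad\text{for every integral curve }\Gamma\subset X.
\end{equation}
Theorem \ref{general} shows that, if $3\delta\le\dim|L|$, then $V_\delta(L)$ is nonempty, smooth and irreducible, and the nodes of its general member are general points of $X$. This is the whole range in which the nodes can be general, and it extends to about $L^2/6$.

Beyond that range, general points are no longer the nodes of any curve in $|L|$, so the Severi variety is not swept out by linear systems with general assigned nodes. Theorem \ref{beyond} shows that irreducibility nevertheless persists up to $\delta\le 7L^2/40$, provided that $L/4$ is close to an integral class. For any ample $A$, both theorems apply to all $L$ such that $L-m_0A$ is nef, where $m_0$ depends only on $(X,A)$, see Corollary \ref{uniform}.

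The proof goes as follows. Most of the nodes are assigned, and the others are allowed to move on a fixed smooth curve. The resulting parameter space is proper over the space of the assigned nodes. Bogomolov's theorem shows that it is smooth in codimension one, although it may contain reducible and non-reduced curves. A positivity argument then forces each of its components to dominate the space of the assigned nodes, and the connectedness theorem of Fulton and Lazarsfeld leaves room for only one component.

Our use of Bogomolov's theorem follows \cite{Re}, \cite{BS} and \cite{CS}. Placing some of the points on a curve goes back to Hirschowitz \cite{Hi}. Components with nodes in special position were studied through their degenerate members in \cite{CD}, for $K3$ surfaces. The existence of a component with general nodes can also be approached through weak defectivity \cite{CC2}. The new point is that there are no other components.

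In the final section it is shown that $V_\delta(L)$ can be reducible for $\delta=L^2/4$ and arbitrarily positive $L$. The quadratic order is therefore sharp, and the best universal constant lies between $7/40$ and $1/4$. We do not determine it.

\section{Notation and Background}

Throughout, $X$ is a smooth, connected, complex projective surface with canonical class $K$. Except in Section \ref{reducible}, $L$ is an ample line bundle satisfying \eqref{P}. We set
\[
\eps=10^{-3},\qquad d=L^2,\qquad r=\dim|L|.
\]
A curve in $|L|$ and an equation for it are denoted by the same letter. For an effective divisor $\Gamma$ we put
\[
a(\Gamma)=\frac{L\cdot\Gamma}{d},\qquad
\varphi(\Gamma)=\Bigl(\frac{a(\Gamma)^2}{2}+\eps\,a(\Gamma)\Bigr)d .
\]
Notice that $\varphi(\Gamma_1)+\varphi(\Gamma_2)\le\varphi(\Gamma_1+\Gamma_2)$. If $\Gamma\ne0$ and $a=a(\Gamma)$, then \eqref{P} and the Hodge index theorem give
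\begin{equation}\label{basic}
1\le\eps ad,\qquad |K\cdot\Gamma|\le\eps ad,\qquad \Gamma^2\le a^2d .
\end{equation}
The first of these inequalities will often be used to absorb additive constants.

A zero-scheme $Z$ is called \emph{independent} if $H^0(L)\to H^0(L\otimes\cO_Z)$ is surjective, and \emph{dependent} otherwise. We write $Z^{(2)}$ for the scheme defined by $\cI_Z^2$. The symmetric powers of a variety $Y$ are denoted by $\operatorname{Sym}^kY$. The variety of curves in $V_\delta(L)$ together with an ordering of their nodes is denoted by $\tV_\delta(L)$. We always assume $\delta\ge1$.

\begin{lem}\label{dimension}
An irreducible family of distinct effective divisors, having $\Gamma$ as a member, has dimension at most $\varphi(\Gamma)$.
\end{lem}
\begin{proof}
Assume first that $\Gamma$ is integral. The Hilbert scheme has dimension at most $h^0(\cO_\Gamma(\Gamma))$ at $\Gamma$. If $h^1(\cO_\Gamma(\Gamma))=0$, this number is $(\Gamma^2-K\cdot\Gamma)/2$. Otherwise it is either zero or at most $\Gamma^2/2+1$, by Clifford's inequality for integral Gorenstein curves. In all cases it is at most $\varphi(\Gamma)$, by \eqref{basic}.

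In general, a dense subset of the family lies in the image of a product of families of integral curves under a map $(\Gamma_i)\mapsto\sum m_i\Gamma_i$. The assertion follows from the superadditivity of $\varphi$.
\end{proof}

\begin{rem}\label{numerics}
By \eqref{P} the classes $\eps L\pm K$ are nef. Adding their squares gives $K^2\ge-\eps^2d$. If $\chi(\cO_X)<0$, then $X$ is birationally ruled and $K^2\le8\chi(\cO_X)$. Hence $\chi(\cO_X)\ge-\eps^2d/8$ in all cases. By Kodaira vanishing,
\begin{equation}\label{RR}
h^0(H)\ge\tfrac12(H^2-K\cdot H)-\tfrac18\eps^2d\qquad\text{whenever $H-K$ is ample.}
\end{equation}
This applies to $L$. Thus $L$ is effective, so $d\ge1000$, and \eqref{RR} and Lemma \ref{dimension} give
\begin{equation}\label{r}
0.498\,d\le r\le0.501\,d .
\end{equation}
\end{rem}

\begin{rem}\label{points}
Effective divisors $\Gamma$ with $a(\Gamma)\le1$ form a projective scheme. By Lemma \ref{dimension}, the $j$-tuples of points lying on such a $\Gamma$ with $\varphi(\Gamma)<j$ form a closed subset of $X^j$ of dimension less than $2j$. In other words, if $j$ general points lie on a divisor $\Gamma$ with $a(\Gamma)\le1$, then $j\le\varphi(\Gamma)$.
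\end{rem}

\begin{defn}
A finite set $Q\subset X$ is \emph{spread} if $\#(Q\cap\Gamma)\le\varphi(\Gamma)$ for every effective divisor $\Gamma$ with $a(\Gamma)\le0.31$.
\end{defn}

By Remark \ref{points}, spread sets of a given cardinality form a nonempty open set. Subsets of spread sets are spread.

The following Lemma is the usual consequence of Bogomolov's theorem, compare \cite{Re,BS}. We include the argument in the form that we need.

\begin{lem}\label{bog}
Let $Z$ be a minimal dependent zero-scheme. Then $Z$ is Gorenstein. If $\length Z\le0.24\,d$, then $Z$ is contained in an effective divisor $\Gamma$ such that $a=a(\Gamma)$ satisfies
\[
0<a<0.501,\qquad \length Z\ge a(0.999-a)\,d .
\]
\end{lem}
\begin{proof}
Let $\lambda$ be a nonzero functional on $H^0(L\otimes\cO_Z)$ which vanishes on the image of $H^0(L)$. By minimality $\lambda$ does not factor through a proper subscheme. It therefore generates the dualizing module of $Z$ at every point, and $Z$ is Gorenstein.

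Put $M=L-K$. As $M-(1-\eps)L$ is nef, $M$ is ample and $M^2\ge0.998\,d$. In particular $H^1(L)=0$. By Serre duality $\lambda$ defines an extension
\[
0\to\cO_X\to\cF\to\cI_Z(M)\to0,
\]
and $\cF$ is locally free because $\lambda$ is a local generator. Here $c_1(\cF)^2=M^2>4\length Z=4c_2(\cF)$. Bogomolov's theorem \cite{Bo} then provides an exact sequence
\[
0\to\cO_X(M-\Gamma)\to\cF\to\cI_Y(\Gamma)\to0,
\]
where $Y$ is finite and $M-2\Gamma$ has positive intersection with every ample class.

Since $(M-\Gamma)\cdot L>0$, the induced map $\cO_X(M-\Gamma)\to\cI_Z(M)$ is nonzero. So $\Gamma$ can be taken effective and containing $Z$. Finally $2ad<M\cdot L\le(1+\eps)d$, and $\length Z=c_2(\cF)\ge\Gamma\cdot(M-\Gamma)\ge a(1-\eps-a)d$ by \eqref{basic}.
\end{proof}

A Gorenstein subscheme of a double point $q^{(2)}$ has length at most two. This will be used repeatedly.

\begin{rem}\label{smoothing}
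We recall the deformation theory of nodes, see for example \cite{CC1}. Let $S$ be an independent set of ordinary nodes of a curve $C\in|L|$. The pairs $(C',S')$ near $(C,S)$, with $C'$ singular at $S'$, form a smooth germ of dimension $r-\#S$. Its tangent space is $H^0(\cI_S\otimes L)/\langle C\rangle$. Along a tangent vector $\dot C$, the node $q\in S$ moves with the velocity $w$ determined by
\[
\Hess_qC(w,\cdot)=-d_q\dot C .
\]
If $y$ is another node of $C$ and $S\cup\{y\}$ is independent, then the general curve of the germ is smooth near $y$. Suppose that $C$ is nodal, that this holds for all the nodes $y\notin S$, and that the partial normalization of $C$ at $S$ is connected. Then the general curve of the germ belongs to $V_{\#S}(L)$.
\end{rem}

We will also need the following form of Bertini's theorem.

\begin{thm}[{\cite[Theorem 2.1]{FL}}]\label{FL}
Let $f:\cP\to\PP^r$ be a morphism from an irreducible projective variety. If $\Lambda\subset\PP^r$ is any linear subspace of codimension less than $\dim f(\cP)$, then $f^{-1}(\Lambda)$ is connected.
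\end{thm}

\section{The Position of the Nodes}

In this section it is shown that, on every component of the Severi variety, a fixed proportion of the nodes moves freely. Part i) below is essentially contained in \cite{CS}.

\begin{prop}\label{position}
Let $\delta\le0.175\,d$.
\begin{enumerate}
\item[i)] The nodes of any $C\in V_\delta(L)$ are independent. Hence $V_\delta(L)$, if nonempty, is smooth of pure dimension $r-\delta$.
\item[ii)] Let $V$ be a component of $\tV_\delta(L)$ and let $j\le\min\{\delta,\,0.05\,d\}$. The map $V\to X^j$ given by any $j$ of the nodes is dominant.
\item[iii)] The nodes of the general member of $V$ form a spread set.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S$ be the set of nodes of $C$, and let $T\subset S$ consist of $j\le0.05\,d$ points. Suppose that $S\cup T^{(2)}$ is dependent, and let $Z$ be a minimal dependent subscheme. Let $s$ be the cardinality of its support and let $t\le j$ be the number of points at which it has length two. Then $\length Z=s+t\le0.225\,d$. Let $\Gamma$ and $a$ be as in Lemma \ref{bog}.

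Since $C$ is irreducible and $a<1$, $C$ is not a component of $\Gamma$. Hence $2s\le C\cdot\Gamma=ad$. As also $s\le\delta$, we get
\begin{equation}\label{psi}
t\ge\psi(a)\,d,\qquad\text{where }\ \psi(a)=a(0.999-a)-\min\{a/2,\,0.175\}.
\end{equation}
For $a\le0.35$ one has $\psi(a)=a(0.499-a)$. Moreover $\psi(a)>0.052$ for $0.33\le a\le0.501$. In particular $\psi(a)>0$, which is impossible if $T$ is empty. Together with Remark \ref{smoothing}, this proves i).

We prove ii) by induction on $j$, taking $C$ general in $V$. Suppose again that $S\cup T^{(2)}$ is dependent. Since $t\le0.05\,d$, \eqref{psi} gives $a<0.33$. By induction, any $t-1$ of the nodes are general points of $X$. Remark \ref{points} and \eqref{basic} then give
\[
a(0.499-a)\,d\le t\le\varphi(\Gamma)+1\le(a^2/2+2\eps a)\,d .
\]
This means $0.497\le1.5\,a$, contradicting $a<0.33$. So $S\cup T^{(2)}$ is independent. By Remark \ref{smoothing} the points of $T$ can be given arbitrary velocities, and ii) follows.

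Finally, if $a(\Gamma)\le0.31$ then $\lfloor\varphi(\Gamma)\rfloor+1\le0.0484\,d+1\le0.05\,d$. Thus iii) follows from ii) and Remark \ref{points}.
\end{proof}

\section{Nodes on a Fixed Curve}\label{fixed}

When $3\delta>r$ an auxiliary curve is needed. It is provided by the following condition:
\begin{equation}\label{H}
\text{there is a line bundle $H$ such that $H-0.249\,L$ and $0.251\,L-H$ are nef.}
\end{equation}
Reider's theorem \cite{Re} states that $K+M$ is very ample if $M$ is nef, $M^2\ge10$, and $M\cdot\Gamma\ge3$ for all curves $\Gamma$. Therefore \eqref{P} and \eqref{H} imply that $H$ and $L-H$ are very ample. Moreover \eqref{RR} gives $\dim|H|\ge0.029\,d$.

In this section $\delta\le0.175\,d$, and one of the following two cases occurs.
\begin{enumerate}
\item[(A)] $3\delta\le r$. We put $u=0$ and $E=0$.
\item[(B)] $3\delta>r$ and \eqref{H} holds. We put $u=3\delta-r+1$ and we fix a smooth curve $E\in|H|$.
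\end{enumerate}
We are going to assign $p=\delta-u$ nodes and to let the other $u$ move on $E$. Put $n=r-2u-p$. By \eqref{r},
\begin{equation}\label{counts}
u\le0.028\,d,\qquad 2u+p\le0.203\,d,\qquad n-1\ge0.294\,d,\qquad n-1\ge p+0.147\,d .
\end{equation}
In case (A) one has $n-2p=r-3\delta\ge0$. In case (B) one has $p=r-2\delta-1>0$ and
\begin{equation}\label{caseB}
n-2p=1,\qquad u+1\le\dim|H|\le\varphi(E),\qquad a(E)\ge0.249 .
\end{equation}
A divisor $N\in\operatorname{Sym}^uE$ is regarded as a zero-scheme on $X$. It is empty in case (A). As $N$ is a local complete intersection, $N^{(2)}$ has length $3u$, and these schemes form a flat family. Notice that $N^{(2)}\subset2E$.

\begin{lem}\label{independent}
Let $N\in\operatorname{Sym}^uE$, let $Q$ be a spread set disjoint from $E$, and let $Y$ be a set of at most two further points. Every subscheme of $N^{(2)}\cup Q^{(2)}\cup Y$ of length at most $0.212\,d+2$ is independent.
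\end{lem}
\begin{proof}
Otherwise, let $Z$ be a minimal dependent subscheme of such a scheme, and let $\Gamma$ and $a$ be as in Lemma \ref{bog}. By \eqref{basic} we have $a(0.997-a)\le0.212$, hence $a<0.31$.

Since $Z$ is Gorenstein and $Q$ is spread, the part of $Z$ supported on $Q$ has length at most $2\varphi(\Gamma)$. The part supported on $Y$ has length at most $2\le2\eps ad$. Therefore the part $Z_N$ supported on $N$ satisfies
\[
\length Z_N\ge a(0.995-2a)\,d>0 .
\]
This settles case (A).

In case (B), assume first $a\le0.24$. Then $E$ is not a component of $\Gamma$, and
\[
0.515\,ad\le\length Z_N\le2E\cdot\Gamma\le0.502\,ad ,
\]
which is absurd. If $0.24\le a\le0.31$, then $\length Z_N\ge0.116\,d>3u$, which is also absurd.
\end{proof}

In particular every $N^{(2)}$ is independent. Hence
\[
\cP=\{(G,N)\in|L|\times\operatorname{Sym}^uE\ :\ N^{(2)}\subset G\}
\]
is a projective bundle over $\operatorname{Sym}^uE$. It is a smooth, irreducible, projective variety of dimension $r-2u$. Let $f:\cP\to|L|$ be the projection, and write $\cO(1)$ for the pull-back of the hyperplane bundle. The support of $N$ lies in $\Sing G$, so $f^{-1}(G)$ is finite unless $E$ is a multiple component of $G$.

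Let $U\subset(X\setminus E)^p$ be the nonempty open set of the $p$-tuples $Q=(q_1,\dots,q_p)$ of distinct points which form a spread set.

\begin{defn}
The \emph{incidence scheme} is
\[
I=\{(G,N,Q)\in\cP\times U\ :\ G\text{ is singular at }q_1,\dots,q_p\}.
\]
More precisely, $I$ is the zero scheme of the section given by the first jets of $G$ at the $q_i$. This is a section of the bundle $\cO(1)\otimes\bigoplus_iJ^1(L)_{q_i}$, of rank $3p$. A point of $I$ is \emph{regular} if $G$ is reduced and the differential of this section is surjective. The closed set of non-regular points is denoted by $\Sigma$.
\end{defn}

The scheme $I$ is proper over $U$. Each of its components has dimension at least $n$, and $I$ is smooth of dimension $n$ at its regular points.

To describe the tangent spaces, we attach a zero-scheme $Z_b\subset N^{(2)}\cup Q^{(2)}$ to each point $b=(G,N,Q)\in I$.

Near a point of $N$, choose coordinates $y,z$ such that $E=\{y=0\}$ and $\cI_N=(y,z^k)$. Write
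\[
G=g_1y^2+2g_2yz^k+g_3z^{2k}.
\]
A first order deformation of $N$ in $E$ replaces $z^k$ by $z^k+\tau\nu$, where $\tau^2=0$ and $\nu\in\cO_N$. The section $G+\tau\dot G$ lies in the square of the deformed ideal if and only if
\[
\dot G\equiv2\nu\,(g_2y+g_3z^k)\pmod{\cI_N^2}.
\]
Here we define $Z_b$ by the ideal $\cI_N^2+(g_2y+g_3z^k)$. Its quotient by $\cI_N^2$ is a cyclic $\cO_N$-module, so $Z_b$ has length at least $2k$ at this point.

At a point $q\in Q$, the first order condition on $\dot G$ and on the velocity $w$ of $q$ is
\[
\dot G(q)=0,\qquad d_q\dot G+\Hess_qG(w,\cdot)=0 .
\]
Here we define $Z_b$ by the ideal generated by $\mathfrak m_q^2$ and the partial derivatives of $G$. Its length at $q$ is $1+\operatorname{corank}\Hess_qG$.

These computations show the following.
\begin{enumerate}
\item[(T1)] For every tangent vector to $I$ at $b$, the section $\dot G$ vanishes on $Z_b$.
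\item[(T2)] If $Z_b$ is independent and $G$ is reduced, then $b$ is regular.
\item[(T3)] $\length Z_b\ge2u+p+\#\{q\in Q:\ \Hess_qG\text{ is degenerate}\}$.
\end{enumerate}
To see (T2), notice that every section which vanishes on the part of $Z_b$ supported on $N$ comes from a tangent vector to $\cP$. By independence, such sections can be prescribed arbitrarily on the part of $Z_b$ supported on $Q$. The remaining directions in the jet spaces are the images of the Hessians, and they are obtained by moving $Q$.

The following Proposition is the key step.

\begin{prop}\label{codim}
The scheme $I$ has pure dimension $n$, and $\dim\Sigma\le n-2$. In case (A), at the general point $(G,Q)$ of any component of $I$, the curve $G$ has ordinary nodes at $Q$ and no other singularities.
\end{prop}
\begin{proof}
Let $B\subset I$ be an irreducible subvariety with $\dim B\ge n-1$, and let $b=(G,N,Q)$ be its general point. Let $D$ be the reduced sum of the multiple components of $G$, and write $G=2D+R$. Put $\alpha=a(D)\le1/2$ and $j=\#(Q\cap D)$.

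\emph{Step} 1. We show that $\alpha<0.13$. By Lemma \ref{dimension}, the curve $G$ depends on at most $\varphi(D)+\varphi(R)$ parameters. Once $G$ is fixed, $Q$ depends on at most $j$ parameters. There are finitely many choices for $N$, unless we are in case (B) and $E\subset D$. In that event $N$ depends on at most $u$ parameters, but $D$ depends on at most $\varphi(D-E)\le\varphi(D)-u$ parameters, by \eqref{caseB}. In all cases
\[
\dim B\le\varphi(D)+\varphi(R)+j,\qquad\text{with }\ a(R)=1-2\alpha .
\]
If $0.13\le\alpha\le0.31$, then $j\le\varphi(D)$ because $Q$ is spread. By convexity in $\alpha$,
\[
\dim B\le\bigl(\alpha^2+\tfrac12(1-2\alpha)^2+\eps\bigr)d\le0.292\,d .
\]
If $0.31\le\alpha\le0.5$, we use $j\le p$ and obtain in the same way
\[
\dim B\le\bigl(\tfrac12\alpha^2+\tfrac12(1-2\alpha)^2+\eps\bigr)d+p\le0.126\,d+p .
\]
Both inequalities contradict \eqref{counts}. Hence $\alpha<0.13$. In particular $E$ is not a multiple component of $G$, and $j\le\varphi(D)<0.009\,d$.

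\emph{Step} 2. We show that $D=0$. By Step 1, the image $B'$ of $B$ in $|L|$ has dimension at least $n-1-j$. By generic smoothness, its tangent space at $G$ is the image of $T_bB$.

Every $\dot G$ in this tangent space vanishes on $Z_b$, by (T1). It also vanishes on $\Sing G$. Indeed, as $b$ is general, the points of a dense subset of $\Sing G$ extend to local families of singular points over $B$. It suffices to differentiate the identity $G(x)=0$ along such a family and to use $d_xG=0$.

Let $Y\subset\Sing G$ be any set of at most two points outside the support of $Z_b$, and put $Z=Z_b\cup Y$. Suppose that $\length Z\ge2u+p+j+2$, and choose a subscheme of exactly this length. By \eqref{counts} and Step 1 its length is at most $0.212\,d+2$, so it is independent by Lemma \ref{independent}. This gives $\dim B'\le n-j-2$, a contradiction. Therefore
\begin{equation}\label{short}
\length Z\le2u+p+j+1 .
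\end{equation}
On the other hand, the Hessian of $G$ is degenerate at each point of $Q\cap D$. So $\length Z_b\ge2u+p+j$ by (T3). If $D\neq0$, one could take for $Y$ two points of $D$ and violate \eqref{short}. Hence $D=0$ and $j=0$.

\emph{Step} 3. By \eqref{short} and Lemma \ref{independent}, $Z$ is independent. By (T2) the point $b$ is regular. Thus $\Sigma$ contains no subvariety of dimension at least $n-1$, and $I$ has pure dimension $n$.

Finally, let $B$ be a component of $I$. Then $n=\dim B'\le r-\length Z$, so that $\length Z\le2u+p$ for every choice of $Y$. By (T3), the Hessians at $Q$ are nondegenerate and $Y$ must be empty. In case (A) this is the last assertion.
\end{proof}

\begin{lem}\label{dominant}
Every irreducible component $J$ of $I$ maps onto $U$.
\end{lem}
\begin{proof}
The image $U'$ of $J$ is closed. Suppose that $U'\ne U$, and let $Q$ be a general point of $U'$. The fibre $J_Q$ is projective, of pure dimension $n-\dim U'\ge n-2p+1\ge1$. By Proposition \ref{codim}, $\Sigma\cap J_Q$ has codimension at least two in $J_Q$. Cutting by general hyperplanes, we find a complete integral curve $T\subset J_Q$ consisting of regular points.

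All the curves $G$ parametrized by $T$ are reduced, and $Q$ is constant. Hence $T\to|L|$ is finite, and $\cO_T(1)$ has positive degree. As $Q$ is constant, the jet bundles are trivial on $T$. Regularity then gives an exact sequence
\[
0\to T_I|_T\to T_{\cP\times U}|_T\to\cO_T(1)^{\oplus3p}\to0 .
\]
Let $\xi$ be a nonzero covector to $U$ at $Q$ which vanishes on $T_QU'$. It defines a nonzero homomorphism $T_{\cP\times U}|_T\to\cO_T$. Near $T$ the scheme $I$ is smooth, so it coincides with $J$ and it maps into $U'$. Therefore this homomorphism vanishes on $T_I|_T$. It descends to a nonzero homomorphism $\cO_T(1)^{\oplus3p}\to\cO_T$, which is impossible.
\end{proof}

\begin{prop}\label{irreducible}
If $I$ is nonempty, then it is irreducible.
\end{prop}
\begin{proof}
By Proposition \ref{codim} and Lemma \ref{dominant}, it is enough to show that the fibre $I_Q$ over a general $Q\in U$ is irreducible. We have $I_Q=f^{-1}(\Lambda_Q)$, where $\Lambda_Q\subset|L|$ is the linear space of the curves singular at $Q$. In case (A), $\cP=|L|$ and there is nothing more to prove.

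In case (B), \eqref{caseB} gives $\dim\Sigma\le n-2<2p$. So $I_Q$ does not meet $\Sigma$, and it is smooth by generic smoothness. Since $I$ contains points with $G$ reduced, $f$ is generically finite onto its image. Hence
\[
\dim f(\cP)=r-2u=3p+1>\operatorname{codim}\Lambda_Q .
\]
By Theorem \ref{FL}, $I_Q$ is connected. Being smooth, it is irreducible.
\end{proof}

\section{Irreducibility of Severi Varieties}

We begin with the range in which the nodes can be assigned freely.

\begin{thm}\label{general}
Let $X$ be a smooth complex projective surface and let $L$ be an ample line bundle satisfying \eqref{P}. Assume $3\delta\le\dim|L|$. Then:
\begin{enumerate}
\item[1)] $V_\delta(L)$ is nonempty, smooth and irreducible, of dimension $\dim|L|-\delta$;
\item[2)] the nodes of its general member are $\delta$ general points of $X$, and $V_\delta(L)$ is birational to $\PP^{\dim|L|-3\delta}\times\operatorname{Sym}^\delta X$;
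\item[3)] the monodromy group of the nodes is the full symmetric group.
\end{enumerate}
\end{thm}
\begin{proof}
By \eqref{r} we have $\delta\le0.167\,d$, so we are in case (A) of Section \ref{fixed}. As $r\ge3\delta$, the scheme $I$ is nonempty. By Proposition \ref{irreducible} it is irreducible. At its general point $(G,Q)$, the curve $G$ has nodes at $Q$ and is smooth elsewhere, by Proposition \ref{codim}.

Suppose that $G=\Gamma+\Gamma'$, with both divisors effective and nonzero, and $a=a(\Gamma)\le1/2$. All the points of $\Gamma\cap\Gamma'$ are nodes of $G$, so
\[
a(1-a)\,d\le\Gamma\cdot\Gamma'\le\#(Q\cap\Gamma)\le\delta .
\]
This forces $a<0.31$. Since $Q$ is spread we get $1-a\le a/2+\eps$, which is false. Hence $G\in V_\delta(L)$.

The open subset of $\tV_\delta(L)$ on which the nodes are spread is therefore a nonempty open subset of $I$. It is dense in $\tV_\delta(L)$ by Proposition \ref{position}, iii). So $\tV_\delta(L)$ is irreducible. This proves 3), and also 1) in view of Proposition \ref{position}, i).

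By Lemma \ref{dominant}, $I$ dominates $X^\delta$. Its general fibre is a linear system of dimension $n-2p=r-3\delta$, which does not depend on the ordering of the points. Hence $V_\delta(L)$ is birational to the projectivization of a vector bundle of rank $r-3\delta+1$ on an open subset of $\operatorname{Sym}^\delta X$. This proves 2).
\end{proof}

\begin{rem}
The range in Theorem \ref{general}, 2) is optimal. If $3\delta>r$ and $\delta\le0.175\,d$, then every component of $V_\delta(L)$ has dimension $r-\delta<2\delta$, so its nodes are in special position. For larger $\delta$ they cannot be general either. Indeed, by 2), $\lfloor r/3\rfloor$ general double points leave a linear system of dimension at most two, with reduced general member. A further general double point either imposes three conditions on it, or leaves only a curve which is not nodal, by Sard's theorem applied to the map that the system defines.
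\end{rem}

Irreducibility, on the other hand, continues to hold past this range.

\begin{thm}\label{beyond}
Let $X$ be a smooth complex projective surface and let $L$ be an ample line bundle satisfying \eqref{P} and \eqref{H}. For every $\delta\le\frac7{40}L^2$, the Severi variety $V_\delta(L)$ is nonempty, smooth and irreducible, of dimension $\dim|L|-\delta$.
\end{thm}
\begin{proof}
By Theorem \ref{general} we can assume $3\delta>r$. Smoothness and dimension are given by Proposition \ref{position}, i).

To prove nonemptiness, take smooth curves $E\in|H|$ and $C'\in|L-H|$ meeting transversally. They have $H\cdot(L-H)\ge0.186\,d>\delta$ common points. We claim that any $\delta+1$ points of $E$ are independent. Otherwise, Lemma \ref{bog} applies to a minimal dependent subset $Z$ and gives $a(0.999-a)\le0.176$. Then $a<0.24$, so $E$ is not a component of $\Gamma$, and
\[
a(0.999-a)\,d\le\length Z\le E\cdot\Gamma\le0.251\,ad ,
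\]
which is absurd. By Remark \ref{smoothing}, we can keep $\delta$ nodes of $E+C'$ and smooth the others. The result is a member of $V_\delta(L)$.

To prove irreducibility, let $u=3\delta-r+1$ and let $V$ be a component of $\tV_\delta(L)$. We have $u+1\le\min\{\delta,\,0.05\,d\}$ and $u+1\le\dim|H|$. By Proposition \ref{position}, there is a dense open set $V^0\subset V$ on which the following two properties hold. The nodes are spread. The first $u$ nodes, together with any one of the others, impose independent conditions on $|H|$.

Consider the pairs $(C,E)\in V^0\times|H|$ such that $E$ contains the first $u$ nodes of $C$. They form a projective bundle over $V^0$. For the general pair, $E$ contains no other node of $C$. Moreover this bundle dominates $|H|$. Indeed $V^0$ dominates $X^u$, and on a smooth member of $|H|$ any $u$ general points impose independent conditions on $|H|$.

There are finitely many components $V$. We can therefore choose a single smooth curve $E\in|H|$ with the following property: every $V$ contains a curve whose nodes are spread, and exactly the first $u$ of them lie on $E$.

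We apply case (B) of Section \ref{fixed} to this curve $E$. Let $I^0\subset I$ be the open subset where $N$ is reduced, $G\in V_\delta(L)$ and $\Sing G=N\cup Q$. By the choice of $E$, the image of $I^0$ meets every component of $V_\delta(L)$. By Proposition \ref{irreducible} this image is irreducible. As $V_\delta(L)$ is smooth, its components are disjoint, and so there is only one.
\end{proof}

\begin{cor}\label{uniform}
Let $A$ be an ample line bundle on a smooth complex projective surface $X$. There is an integer $m_0$ such that the conclusions of Theorems \ref{general} and \ref{beyond} hold for every line bundle $L$ with $L-m_0A$ nef.
\end{cor}
\begin{proof}
Let $e_1,\dots,e_\rho$ be a basis of the lattice of divisors modulo numerical equivalence. Choose an integer $c\ge1$ such that $cA\pm K$ are nef, and $cA+\sum\theta_ie_i$ is nef whenever all $|\theta_i|\le1$. Put $m_0=1000c$. Then \eqref{P} holds. A line bundle $H$ as in \eqref{H} is obtained by rounding the coordinates of $L/4$ to integers.
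\end{proof}

\begin{exmp}
Let $X\subset\PP^3$ be any smooth surface of degree $e$, and let $L=\cO_X(m)$ with $m\ge1000\max\{1,|e-4|\}$. Then \eqref{P} holds, and so does \eqref{H} with $H=\cO_X(\lfloor m/4\rfloor)$. Hence $V_\delta(L)$ is irreducible for $\delta\le7em^2/40$. In \cite{CC1} it is asked whether Severi varieties on a general surface in $\PP^3$ have only one regular component. In this range the answer is positive, with no generality assumption.
\end{exmp}

\begin{exmp}
Let $K$ be ample and let $m\ge1000$. Then $L=mK$ satisfies \eqref{P}, and \eqref{H} holds with $H=\lfloor m/4\rfloor K$. Thus $V_\delta(mK)$ is irreducible for $\delta\le7m^2K^2/40$. Notice that the bound on $m$ does not depend on the surface.
\end{exmp}

\section{Reducible Severi Varieties}\label{reducible}

In this section we show that the constant $7/40$ in Corollary \ref{uniform} cannot be replaced by $1/4$. Components are distinguished by the splitting of their members in an \'etale cover. The same mechanism appears in \cite{CDGK} for Enriques surfaces and in \cite{Za} for abelian surfaces.

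\begin{prop}
Assume that $\operatorname{Pic}(X)$ contains an element $\eta$ of order two, and let $A$ be ample. For $k\gg0$, $L=4kA$ and $\delta=L^2/4$, the Severi variety $V_\delta(L)$ is disconnected.
\end{prop}
\begin{proof}
Put $H=kA$, so that $\delta=4H^2$. Let $\pi:X'\to X$ be the \'etale double cover defined by $\eta$. The normalizations of the members of $V_\delta(L)$ form a smooth proper family. Hence the triviality of the pull-back of $\eta$ to the normalization is an open and closed condition on $V_\delta(L)$. We show that both possibilities occur.

Let $s\in H^0(2H)$ and $t\in H^0(2H+\eta)$ be general, and let $C\in|L|$ be defined by $s^2=t^2$. The curve $C_+=\{\pi^*s=\pi^*t\}$ is a general member of $|\pi^*(2H)|$, so it is smooth and connected. It meets its conjugate transversally, exactly over the $4H^2$ points where $s=t=0$. Therefore $C\in V_\delta(L)$ and $C_+$ is its normalization. The pull-back of $\eta$ to $C_+$ is trivial.

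Now let $E_1,\dots,E_4\in|H|$ be general, and let $S$ be the set of the $6H^2$ nodes of $C_0=\sum E_i$. The exact sequence
\[
0\to\cO_X\to\cI_S\otimes L\to\bigoplus_i\cO_{E_i}(E_i)\to0
\]
gives $h^1(\cI_S\otimes L)\le c:=q(X)+4p_g(X)$ for $k\gg0$. So the linear relations among the evaluations of $H^0(L)$ at the points of $S$ form a subspace $\mathcal R\subset\mathbb C^S$ of dimension at most $c$.

For $k\gg0$ any $c$ points are independent, so each nonzero relation involves more than $c$ points. We can then find two disjoint subsets $S_1,S_2\subset S$, each with at most $c$ elements, such that both projections $\mathcal R\to\mathbb C^{S_i}$ are injective. Indeed, once $S_1$ is chosen, the projection of $\mathcal R$ to $\mathbb C^{S\setminus S_1}$ is still injective.

Choose $S'\subset S\setminus(S_1\cup S_2)$ with $\delta$ elements, missing at least one point of each $E_i\cap E_j$. This is possible for $k\gg0$. For every $y\in S$, the set $S'\cup\{y\}$ is disjoint from $S_1$ or from $S_2$, hence it is independent. The partial normalization $C_0'$ of $C_0$ at $S'$ is connected. By Remark \ref{smoothing}, $C_0$ deforms to curves in $V_\delta(L)$ whose normalizations specialize to $C_0'$.

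The curves $\pi^{-1}(E_i)$ are ample, hence connected. So $\eta$ is nontrivial on each $E_i$, and its pull-back to $C_0'$ has no nonzero sections. By semicontinuity the same is true on the nearby normalizations, where $\eta$ is therefore nontrivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Arbarello, M. Cornalba, Footnotes to a paper of Beniamino Segre, Math. Ann. 256 (1981) 341--362.

\bibitem{Ba} E. Ballico, On the irreducibility of the Severi variety of nodal curves in a smooth surface, Arch. Math. 113 (2019); arXiv:1905.07116.

\bibitem{BS} M. C. Beltrametti, A. J. Sommese, Zero cycles and $k$-th order embeddings of smooth projective surfaces, in: Problems in the Theory of Surfaces and their Classification (Cortona, 1988), Sympos. Math. 32, Academic Press, 1991, 33--48.

\bibitem{Bo} F. A. Bogomolov, Holomorphic tensors and vector bundles on projective varieties, Math. USSR Izv. 13 (1979) 499--555.

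\bibitem{BL} A. Bruno, M. Lelli-Chiesa, Irreducibility of Severi varieties on $K3$ surfaces, arXiv:2112.09398.

\bibitem{CC1} L. Chiantini, C. Ciliberto, On the Severi varieties of surfaces in $\PP^3$, J. Algebraic Geom. 8 (1999) 67--83.

\bibitem{CC2} L. Chiantini, C. Ciliberto, Weakly defective varieties, Trans. Amer. Math. Soc. 354 (2002) 151--178.

\bibitem{CS} L. Chiantini, E. Sernesi, Nodal curves on surfaces of general type, Math. Ann. 307 (1997) 41--56.

\bibitem{CD} C. Ciliberto, Th. Dedieu, On the irreducibility of Severi varieties on $K3$ surfaces, Proc. Amer. Math. Soc. 147 (2019); arXiv:1809.03914.

\bibitem{CDGK} C. Ciliberto, Th. Dedieu, C. Galati, A. L. Knutsen, A note on Severi varieties of nodal curves on Enriques surfaces, in: Birational Geometry and Moduli Spaces, Springer INdAM Series 39, 29--36; arXiv:1811.06435.

\bibitem{FL} W. Fulton, R. Lazarsfeld, Connectivity and its applications in algebraic geometry, in: Algebraic Geometry (Chicago, 1980), Lecture Notes in Math. 862, Springer, 1981, 26--92.

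\bibitem{Ha} J. Harris, On the Severi problem, Invent. Math. 84 (1986) 445--461.

\bibitem{Hi} A. Hirschowitz, La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables, Manuscripta Math. 50 (1985) 337--388.

\bibitem{K1} T. Keilen, Irreducibility of equisingular families of curves, Trans. Amer. Math. Soc. 355 (2003) 3485--3512.

\bibitem{K2} T. Keilen, Irreducibility of equisingular families of curves -- improved conditions, Comm. Algebra 33 (2005) 455--466.

\bibitem{Km} M. Kemeny, The universal Severi variety of rational curves on $K3$ surfaces, Bull. Lond. Math. Soc. 45 (2013) 159--174.

\bibitem{Re} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988) 309--316.

\bibitem{Tr} R. Treger, Plane curves with nodes, Canad. J. Math. 41 (1989) 193--212.

\bibitem{Za} A. Zahariuc, The Severi problem for abelian surfaces in the primitive case, arXiv:1811.01281.

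\end{thebibliography}

\end{document}
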